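\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\M}{{\mathcal M}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HD}{\dim_{\mathrm H}}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\diam}{\operatorname{diam}}

\title{An explicit dimension gap for real Feigenbaum Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is not known whether the Julia set $\J_c$ of a real quadratic polynomial $z^2+c$ can have Hausdorff dimension $2$, or positive area. We prove that $\HD(\J_c)\le 2-10^{-5}$ for a large class of real infinitely renormalizable maps. Their renormalizations may be chosen, in any order, from a list of types which contains doubling, tripling, the type closest to the tip $c=-2$ in each period, and a definite proportion of all the types of each large period. For doubling alone, the inequality $\HD(\J_c)<2$ is a computer-assisted theorem of Dudko and Sutherland. Our proof needs no computer.

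The main tool is a Lyapunov function built from horodiscs at the real preimages of the critical point. Subharmonicity of the Poincar\'e series reduces the estimate of its drift to the sign of one elementary integral.
\end{abstract}

\section{Introduction}

\paragraph{Real parameters and the upper dimension envelope.}
Let $f_c(z)=z^2+c$, let $\J_c$ be its Julia set and let $\M$ be the Mandelbrot set. In their work on a problem of Yoccoz, Dobbs, Graczyk and Mihalache \cite{DGM1,DGM2} found the lower envelope of $c\mapsto\HD(\J_c)$ at the tip of $\M$. To first order it is $1+\Omega\sqrt{|c+2|}$, with an explicit $\Omega$. Over complex parameters the upper envelope equals $2$, by Shishikura's theorem \cite{Sh}. Over real parameters it is unknown. Small copies of $\M$ accumulate at the tip, so the question involves the whole real family: can $\HD(\J_c)$ equal $2$ for a real $c$, and can $\J_c$ have positive area?

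The area problem concerns infinitely renormalizable maps, since all other real quadratic Julia sets have zero area, by work of Lyubich \cite{Ly} and Shishikura. Avila and Lyubich showed that some infinitely renormalizable Julia sets have dimension close to $1$ \cite{AL06}, while others, with non-real $c$, have positive area \cite{AL22}. The outcome depends on whether orbits tend to move towards deeper levels of renormalization or away from them \cite{AL08}. When the scaling factors are very small, they move away. For small periods there is no small parameter to exploit.

Dudko and Sutherland \cite{DS} proved with computer assistance that $\HD(\J_c)<2$ for the period-doubling Feigenbaum map. The same inequality is conjectured for the ten other real parameters of stationary combinatorics, of length at most six, listed in \cite{DGT}; see also \cite{Du}. Lower bounds on the dimension are given in \cite{LZ,DGT}.

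\subparagraph{Main results.}
Let $c$ be real and let $f_c$ be infinitely renormalizable, with renormalization periods $1=p_0<p_1<\cdots$, none omitted. Let $F_n$ be a real linear rescaling of $f_c^{p_n}$ with a minimum at $0$, and let $P=p_{n+1}/p_n$. The \emph{type} at level $n$ is the word formed by the signs of $F_n^j(0)$, $1\le j<P$. We use two families of types.
\begin{itemize}
\item The \emph{extremal type} of period $P\ge2$ is one minus followed by $P-2$ pluses. Its window is the closest to $-2$ among those of period $P$.
\item A \emph{tip type of depth $k$} begins with one minus followed by a run of exactly $k$ pluses, and all its other runs of pluses have length at most $k-3$.
\end{itemize}

\begin{theo}\label{theo:main}
There is an absolute constant $k_0$ with the following property. Let $f_c$ be real and infinitely renormalizable, and suppose that its type at every level is either extremal or a tip type of depth at least $k_0$. Then
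$$\HD(\J_c)\le 2-10^{-5}.$$
In particular, $\J_c$ has zero area.
\end{theo}

Nothing is assumed about the order or the frequency of the types, and the periods may be unbounded. For every large $P$, the theorem allows a proportion at least $2^{-8}$ of the types of period $P$ (Lemma~\ref{lem:count}). In each of the periods $2$, $3$ and $4$ the extremal type is the only one.

\begin{coro}\label{cor:small}
If $c$ is real and $p_{n+1}/p_n\le4$ for every $n$, then $\HD(\J_c)\le2-10^{-5}$.
\end{coro}

Thus we obtain an explicit bound in the Dudko--Sutherland theorem, together with the same bound for period tripling and for every mixture of doubling and tripling. Theorem~\ref{theo:main} settles six of the ten cases of \cite{DGT}: the extremal types of periods $3$, $4$, $5$, $6$, and the two alternations of doubling and tripling.

The proof rests on a criterion which makes no mention of renormalization. A point $\zeta$ is \emph{precritical} if $f_c^n(\zeta)=0$ for some $n\ge0$. When $0$ is not periodic, $n$ is unique and we set
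$$D(\zeta):=|Df_c^n(\zeta)|.$$

\begin{theo}\label{theo:crit}
Let $c\in[-2,0)$ and suppose that $0$ is not periodic. Assume that every precritical point $\zeta\ne0$ on the two axes satisfies
\begin{equation}\label{eqn:24}
D(\zeta)\ge2\ \text{ if }\zeta\in\R,\qquad D(\zeta)\ge4\ \text{ if }\zeta\in i\R .
\end{equation}
Let $\delta=2-10^{-5}$. Then the Poincar\'e series $\sum_n\sum_{f_c^n(z)=w}|Df_c^n(z)|^{-\delta}$ converges at every non-real $w$. Moreover, the set of $z\in\J_c$ with
$$\limsup_{n\to\infty}\frac{|\Im f_c^n(z)|}{|f_c^n(z)|}>0$$
has zero $\delta$-dimensional Hausdorff measure.
\end{theo}

\paragraph{Heuristic meaning of the constants $2$ and $4$.}
We measure the depth of a point by a function $H$ which is about $1/|z|$ on the imaginary axis, and which is transported by the real inverse branches of $f_c$. By Julia's lemma, these branches can only make the depth decrease under forward iteration. An increase is possible only near the imaginary axis. Under \eqref{eqn:24}, one step multiplies $H(z)$ by at most $R(\vt)$, where $\vt$ is the angle between $z$ and the imaginary axis and $R$ is explicit. The mean of $\log R$ over all angles is negative. If orbits were equidistributed in angle, they would therefore drift away from the deep levels.

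\paragraph{Subharmonicity in place of distortion control.}
Orbits are not equidistributed in angle. However, their occupation density is a Poincar\'e series, and it is subharmonic off the real line because the critical orbit is real. Its integrals along rays are then convex in the angle and, after symmetrization, smallest on the imaginary axis. So equidistribution is the least favourable case. No distortion constant enters the sign of the drift. This is why the remaining estimates, all in one real variable, can be made by hand.

\paragraph{Related methods.}
Viewing an orbit as a random walk on the levels goes back to Bruin, Keller, Nowicki and van Strien \cite{BKNS}. For Feigenbaum maps, this view was developed by Avila and Lyubich \cite{AL08} and by Levin and \'Swi\c{a}tek \cite{LS}. The computer-assisted proofs of \cite{DS} and, for the quartic Fibonacci map, of Zhang \cite{Zh} compare landing and escape areas at one periodic point of renormalization, using the Koebe theorem. Explicit test functions for transfer operators of quadratic polynomials were used by Bara\'nski, Volberg and Zdunik \cite{BVZ}. On the real line we refine a lemma of Guckenheimer \cite{Gu}, and we follow Epstein's idea \cite{Ep} of a class of maps defined by bounds on the nonlinearity of an inverse branch.

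\paragraph{Limits of the method.}
We do not solve the problem for all real $c$. Condition \eqref{eqn:24} fails near saddle-node bifurcations: for the model $z^2+1/4$, the derivative at the precritical point $i/2$ has modulus $1$. Four of the cases in \cite{DGT} also remain open. The constant $10^{-5}$ has not been optimized.

\paragraph{Organization of the paper.}
Section~\ref{sec:init} contains general estimates at real and imaginary precritical points. Sections~\ref{sec:geom} and~\ref{sec:poin} construct the Lyapunov function and prove Theorem~\ref{theo:crit}; they are independent of the rest. Section~\ref{sec:ren} gives a class of maps preserved by the renormalizations under consideration. Section~\ref{sec:der} verifies \eqref{eqn:24}, and Section~\ref{sec:dim} finishes the proof of Theorem~\ref{theo:main}.

\section{Initial estimates}\label{sec:init}

In this section, $f=f_c$ is real and infinitely renormalizable. We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$, and $A\sim B$ if $A\lesssim B\lesssim A$.

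\subsection{Nice intervals}
An interval $V=(-r,r)$ is \emph{nice} if $|f^j(r)|\ge r$ for all $j$. We use the following standard facts, for which see \cite{MS}.
\begin{itemize}
\item All cycles of $f$ in $\C$ are repelling. The real precritical points are dense in the interval $\J_c\cap\R$, and the central periodic intervals $I_n$, of period $p_n$, shrink to $0$. Their interiors are nice.
\item Each component of the domain of the first entry map to a nice interval $V$ is mapped diffeomorphically onto $V$. So is each component of the domain of the first return map, other than the central one.
\item Iterates of $f$ have negative Schwarzian derivative. A diffeomorphism between intervals with non-positive Schwarzian derivative does not decrease the Poincar\'e metric, whose density on $(x_1,x_2)$ is $(x_2-x_1)/((x-x_1)(x_2-x))$.
\item A compact forward-invariant subset of $\R$ not containing $0$ is uniformly expanding (Misiurewicz, Ma\~n\'e).
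\end{itemize}

\subsection{Expansion at closer returns}
The \emph{first closer return} of a real precritical point $\eta\ne0$ is $f^n(\eta)$, where $n$ is minimal with $|f^n(\eta)|<|\eta|$. Guckenheimer \cite{Gu} showed that $|Df^n(\eta)|\ge1$. We run his argument in the Poincar\'e metric.

\begin{lem}\label{lem:guck}
If $(-r,r)$ is nice and contains $\eta$, and $f^n(\eta)$ is the first closer return, then
$$(r^2-\eta^2)\,|Df^n(\eta)|\ge r^2-f^n(\eta)^2 .$$
\end{lem}
\begin{proof}
Assume $\eta>0$. Let $(e_1,e_2)\ni\eta$ be the maximal interval on which $|f^n(x)|<x$ and $|f^j(x)|>x$ for $0<j<n$. Then $e_1>0$ because $0$ is not periodic, and $e_2\le r$ by niceness. At an endpoint $e$ one of the inequalities becomes an equality. If $|f^j(e)|=e$ with $0<j<n$, then the whole orbit of $e$ has modulus at least $e$. So in all cases $|f^n(e)|=e$. Hence $e$ or $-e$ is periodic, and $|Df^n(e)|\ge1$. Also, $f^n$ is a diffeomorphism on $[e_1,e_2]$.

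Take $\rho>r$, set $\phi(x)=\log\frac{\rho+x}{\rho-x}$ and $G=\phi\circ f^n\circ\phi^{-1}$. Since $S(\phi^{-1})=-1/2$, the Schwarzian derivative satisfies $SG<(|G'|^2-1)/2$. At an interior minimum of $|G'|$ we have $SG\ge0$, so $|G'|>1$ there. At the endpoints, $|G'|=|Df^n(e)|\ge1$. Thus $|G'|\ge1$ throughout. Let $\rho\to r$.
\end{proof}

A first entry to a nice interval $V$ is a succession of closer returns. As precritical points are dense,
\begin{equation}\label{eqn:entry}
\text{every first entry component of $V$ has length at most $|V|$.}
\end{equation}
For a precritical point $\eta\in V=(-r,r)$, put
$$K_V(\eta):=(1-\eta^2/r^2)\,D(\eta).$$
Call $\eta\ne0$ \emph{terminal} if its first closer return is $0$. Following closer returns, we find for each precritical $\eta\in V\setminus\{0\}$ a terminal point $\eta'\in V$ with
\begin{equation}\label{eqn:terminal}
D(\eta)\ge D(\eta'),\qquad K_V(\eta)\ge K_V(\eta')\ge K_V(0)=1 .
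\end{equation}

\subsection{Passing the critical point}
\begin{lem}\label{lem:length}
Let $V=(-r,r)$ be nice and write $f^m(z)=\psi(z^2)$, $m\ge1$. Suppose that $\psi$ maps an open real interval $L\not\ni0$ diffeomorphically onto $V$. If $z$ is precritical and $z^2\in L$, then
$$D(z)\ge\frac{3\sqrt3}{2}\,\frac{r}{\sqrt{|L|}}\;K_V(f^m(z)).$$
In particular, $D(z)>2$ if $|L|\le r^2$, and $D(z)>4$ if $|L|\le0.42\,r^2$.
\end{lem}
\begin{proof}
Let $\eta=f^m(z)$, which is precritical. Let $d$ be the distance from $z^2$ to the endpoint of $L$ nearer to $0$, so $|z|\ge\sqrt d$. Expansion of the Poincar\'e metric gives
$$D(z)=2|z|\,|\psi'(z^2)|\,D(\eta)\ge2\sqrt d\;\frac{|L|}{d(|L|-d)}\;\frac{r^2-\eta^2}{2r}\,D(\eta).$$
It remains to note that $\sqrt d\,(|L|-d)\le\frac{2}{3\sqrt3}|L|^{3/2}$.
\end{proof}

\section{Geometric estimates}\label{sec:geom}

In this section and the next, $f=f_c$ satisfies the hypotheses of Theorem~\ref{theo:crit}. For $z=x+iy$ off the axes, let $\vt\in(0,\pi/2)$ be the angle to the imaginary axis, so $\sin\vt=|x|/|z|$.

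\subsection{Horodiscs}
For a real precritical point $\zeta$ and $z\notin\R$, set
$$H_\zeta(z):=\frac{|\Im z|}{D(\zeta)\,|z-\zeta|^2},\qquad H(z):=\sup_\zeta H_\zeta(z).$$
The superlevel sets of $H$ are unions of horodiscs. Since $D\ge1$ and $|\zeta|\le2$,
\begin{equation}\label{eqn:Hbounds}
\frac{\cos\vt}{|z|}=H_0(z)\le H(z)\le\frac1{|y|},\qquad H(z)\lesssim\frac{|y|}{|z|^2}\ \text{ for }|z|\ge3 .
\end{equation}
Define
$$A(\vt)=\frac14\Big(\frac1{\sin\vt}+0.31\sin\vt\Big),\qquad
B(\vt)=\frac{\sin\vt}2\Big(\frac1{\cos^2\vt}+0.31\Big),$$
$$U(\vt)=\frac{2\sin\vt}{1+\sin\vt},\qquad R=\max\{A,\min\{B,U\}\}.$$

\begin{lem}\label{lem:horo}
For $z$ off the axes,
$$H(f(z))\le\max\big\{A(\vt)H_0(z),\ \min\{B(\vt)H_0(z),\,U(\vt)H(z)\}\big\}.$$
\end{lem}
\begin{proof}
First, for $0<q\le1$ and real $\sigma$,
\begin{equation}\label{eqn:031}
\frac{e^\sigma}{\sinh^2\sigma+q}\le\frac1q+0.31 .
\end{equation}
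Indeed, $e^\sigma\le1+X+X^2/2$ with $X=\sinh\sigma$, and the quadratic $(1/q-0.19)X^2-X+0.31q$ has negative discriminant.

Let $\zeta$ be real and precritical. Then $\zeta\ne c$, so $\zeta=f(\xi)$ with $\xi\ne0$ real or imaginary, and $D(\xi)=2|\xi|D(\zeta)$. Hence
\begin{equation}\label{eqn:Hf}
H_\zeta(f(z))=\frac{4|xy\xi|}{D(\xi)\,|z^2-\xi^2|^2}.
\end{equation}
Write $|z|=e^\sigma|\xi|$. Then $|z^2-\xi^2|^2=4|z\xi|^2(\sinh^2\sigma+q)$, where $q=\sin^2\vt$ if $\xi$ is imaginary and $q=\cos^2\vt$ if $\xi$ is real. Therefore
$$\frac{H_\zeta(f(z))}{H_0(z)}=\frac{\sin\vt}{D(\xi)}\cdot\frac{e^\sigma}{\sinh^2\sigma+q}.$$
By \eqref{eqn:24} and \eqref{eqn:031}, this is at most $A(\vt)$ in the imaginary case and at most $B(\vt)$ in the real case.

In the real case, choose $\xi$ with the sign of $x$. Then $|z+\xi|^2\ge2|\xi|(|z|+|x|)$, and \eqref{eqn:Hf} also gives
\[H_\zeta(f(z))=\frac{4|x\xi|}{|z+\xi|^2}H_\xi(z)\le U(\vt)H(z).\qedhere\]
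\end{proof}

\subsection{The angular integral}
Fix
$$\gamma=1/500,\qquad\eps=\gamma/200=10^{-5},\qquad\delta=2-\eps,$$
and define
$$\kappa(\vt):=\big(R(\vt)^\gamma(\sin\vt)^{-\eps}-1\big)(\cos\vt)^{\gamma-\eps}.$$

\begin{lem}\label{lem:integral}
There is $\vt_0\in(0,\pi/2)$ such that $\kappa>0$ on $(0,\vt_0)$ and $\kappa<0$ on $(\vt_0,\pi/2)$. Moreover, $\int_0^{\pi/2}\kappa<0$.
\end{lem}
\begin{proof}
The function $A$ decreases, while $B$ and $U$ increase. We have
$$B(0.58)<A(0.58)<0.5,\qquad 0.48<A(0.6)<B(0.6)<0.502,$$
and $U(0.6)>0.7$. In particular, $R>0.48$. We estimate $\int\log R$ on four intervals.

On $(0,0.58]$ we have $R=A$ and $\log A\le-\log(4\vt)+0.48\,\vt^2$. The integral is at most
$$0.58(1-\log2.32)+0.16\cdot0.58^3<0.1232 .$$

On $[0.58,0.6]$ we have $R<0.502$, and the integral is less than $-0.0137$.

On $[0.6,0.79]$ we have $R\le B$ and
$$(\log B)'=\cot\vt+\frac{2\tan\vt}{1+0.31\cos^2\vt}\ge\cot\vt+1.65\tan\vt>2.56 .$$
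As $\log B(0.79)<-0.1898$, the integral is less than $-0.1898\cdot0.19-1.28\cdot0.19^2<-0.0822$.

On $[0.79,\pi/2)$ we have $R\le U=1-\tan^2(\theta/2)$, where $\theta=\pi/2-\vt$. Since $\log U\le-\theta^2/4-7\theta^4/96$, the integral is less than $-0.0438$.

Altogether, $\int\log R<-0.0165$. Let $\ell=\log R-\frac1{200}\log\sin\vt$. As $\int_0^{\pi/2}\log\sin=-\frac\pi2\log2$,
$$\int_0^{\pi/2}\ell<-0.011 .$$
On $(0,0.58]$, $\ell$ decreases from $+\infty$ to a negative value. It stays negative afterwards, because $R<0.83$ on $[0.58,0.79]$ and $U\le\sqrt{\sin\vt}$. Since $\kappa=(e^{\gamma\ell}-1)(\cos\vt)^{\gamma-\eps}$, this gives $\vt_0$.

Where $\ell>0$, we have $\ell\le1.01\log(1/\vt)$ and $\kappa\le\gamma\ell+\frac12\gamma^2\ell^2e^{\gamma\ell}$. Elsewhere $-1<\ell\le0$, and $\kappa\le\gamma\ell+\gamma^2(\frac12-\log\cos\vt)$. Integrating, $\int\kappa\le-0.011\gamma+3\gamma^2<0$.
\end{proof}

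\section{Poincar\'e series}\label{sec:poin}

Our Lyapunov function is
$$W(z):=H(z)^\gamma\,|\Im z|^{-\eps}.$$

\begin{lem}\label{lem:drift}
For $z$ off the axes, $\ W(f(z))\,|f'(z)|^\eps-W(z)\le\kappa(\vt)\,|z|^{-\gamma-\eps}$.
\end{lem}
\begin{proof}
As $\Im f(z)=2xy$, the left side equals
$$\big(H(f(z))^\gamma(\sin\vt)^{-\eps}-H(z)^\gamma\big)\,|y|^{-\eps}.$$
If $H(f(z))\le\lambda H_0(z)$, the bracket is at most $(\lambda^\gamma(\sin\vt)^{-\eps}-1)H_0(z)^\gamma$, since $H\ge H_0$. If $H(f(z))\le UH(z)$, the same bound holds with $\lambda=U$, because $U^\gamma(\sin\vt)^{-\eps}\le1$. By Lemma~\ref{lem:horo}, the bound always holds with $\lambda=R$. Finally, $H_0^\gamma|y|^{-\eps}=(\cos\vt)^{\gamma-\eps}|z|^{-\gamma-\eps}$.
\end{proof}

Let $\cL u(w)=\sum_{f(z)=w}u(z)|f'(z)|^{-\delta}$, and set
$$u_0(z)=\frac1{|z-4|\,|z-5|},\qquad G_n=\sum_{j=0}^{n-1}\cL^ju_0,\qquad G=\lim_{n\to\infty}G_n .$$
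All critical values of the iterates of $f$ are real. So every inverse branch $g$ is univalent on each of the two half-planes, and takes non-real values there. On a half-plane, $G_n$ is a finite sum of terms $|g'|^\delta\,u_0\circ g$, each the exponential of a harmonic function.

Since $0$ is not periodic, the critical points of $f^j$ are simple and $0$ is not a critical value. Thus $G_n$ is locally bounded except at finitely many non-zero real points $v$, near which it is $O(|z-v|^{-1})$. At infinity it is $O(|z|^{-\delta})$. With \eqref{eqn:Hbounds}, this shows that $WG_n$ is integrable over $\C$ for every $n$.

\begin{prop}\label{prop:sector}
For every $\vt_1<\pi/2$,
$$\int_{\{\vt\le\vt_1\}}G(z)\,|z|^{-\gamma-\eps}\,dx\,dy<\infty .$$
\end{prop}
\begin{proof}
For $|\vt|<\pi/2$, define
$$m_n(\vt)=\sum_{\pm,\pm}\int_0^\infty G_n(\pm\rho\sin\vt\pm i\rho\cos\vt)\,\rho^{1-\gamma-\eps}\,d\rho .$$
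The function $|z|^{2-\gamma-\eps}G_n(z)$ is again a sum of exponentials of harmonic functions. It is therefore subharmonic in the coordinate $\log z$, which ranges over a strip. It decays exponentially at both ends of the strip, uniformly on closed substrips. Its integral over horizontal translations is subharmonic and depends only on $\arg z$, so it is convex. Hence $m_n$ is convex and even, and so non-decreasing on $[0,\pi/2)$.

We have $\cL G_n\ge G_n-u_0$. Let $C=\int Wu_0$. A change of variables and Lemma~\ref{lem:drift} give
$$-C\le\int W\,(\cL G_n-G_n)=\int\big(W\circ f\;|f'|^\eps-W\big)\,G_n\le\int_0^{\pi/2}\kappa\,m_n\,d\vt .$$
Write the last integral as
$$m_n(\vt_0)\int_0^{\pi/2}\kappa\;+\;\int_0^{\pi/2}\kappa(\vt)\big(m_n(\vt)-m_n(\vt_0)\big)\,d\vt .$$
By Lemma~\ref{lem:integral} and monotonicity, the first term and the second integrand are both non-positive. Consequently, for $\vt_1>\vt_0$,
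$$m_n(\vt_0)\,\Big|\int_0^{\pi/2}\kappa\Big|\le C,\qquad
\big(m_n(\vt_1)-m_n(\vt_0)\big)\int_{\vt_1}^{\pi/2}|\kappa|\le C .$$
So $m_n$ is bounded on $[0,\vt_1]$ independently of $n$. Apply monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:crit}]
By Proposition~\ref{prop:sector} and the sub-mean value inequality, $G(w)<\infty$ at each non-real $w$. The preimages of $w$ lie in a bounded set, on which $u_0$ is bounded below. So the Poincar\'e series converges.

Fix $\vt_1<\vt_2<\pi/2$. Cover $\{0<|z|\le2,\ \vt\le\vt_1\}$ by discs $\Delta$ with centres $w_\Delta$ in this set and radii a small fixed multiple of $|w_\Delta|$. We choose them with bounded overlap and inside $\{\vt\le\vt_2\}$. Sum over all inverse branches $g$ of all iterates. By the Koebe theorem and subharmonicity, with constants depending on $\vt_1$ and $\vt_2$,
$$\sum_g(\diam g(\Delta))^\delta\le C_1|w_\Delta|^\delta\,G(w_\Delta)\le C_2\int_\Delta G(z)|z|^{-\gamma-\eps}\,dx\,dy .$$
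The sum over $\Delta$ is finite. A point of $\J_c$ which visits $\{\vt\le\vt_1\}$ infinitely often lies in infinitely many of the sets $g(\Delta)$. Such points therefore form a set of zero $\delta$-dimensional measure. Let $\vt_1\to\pi/2$.
\end{proof}

\section{Renormalization and nonlinearity}\label{sec:ren}

From now on, $f$ is as in Theorem~\ref{theo:main}.

\subsection{Notation at one level}
Fix $n$. Rescale $f^{p_n}|_{I_n}$ linearly to an even map $F$ of $[-\beta,\beta]$, increasing on $[0,\beta]$, with
$$F(0)=-t,\qquad F(a)=-a,\qquad F(1)=0,\qquad F(\beta)=\beta .$$
The quantities $D$, $K_V$ and $|L|/r^2$ of Section~\ref{sec:init} are unchanged by the rescaling. As all cycles are repelling, we have $0<a<1<t<\beta$, and $F(x)<x$ on $[0,\beta)$. Write $F(z)=\psi(z^2)$. The first entry of $c$ to $I_n$ provides an increasing inverse branch
$$h=\psi^{-1}\colon[-\beta,\beta]\to\R,\qquad h(-t)=0,\quad h(0)=1,\quad h(\beta)=\beta^2 .$$
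Then $g=\sqrt h\colon[-t,\beta]\to[0,\beta]$ is the inverse of $F|_{[0,\beta]}$, and $h(u)>u^2$ on $[0,\beta)$. Put
$$s=h'(0),\qquad N=h''/h',\qquad e=F(t),\qquad V_0=(-a,a).$$
The interval $V_0$ is nice, and the intervals $g^j(V_0)$, $j\ge1$, tile $(a,\beta)$. Both $h$ and $g$ have non-negative Schwarzian derivative. Hence $N$ is non-decreasing, and $h'$ and $g'$ are convex. Also,
\begin{equation}\label{eqn:high}
e>g(-1).
\end{equation}
Otherwise $F^2$ would map $[0,g(-1)]$ monotonically into itself and have a non-repelling cycle.

Let $P=p_{n+1}/p_n$, and let $I'=[-b,b]$ be $I_{n+1}$ in the present coordinate. If $P=2$, then $b=a$. If $P\ge3$, the intervals $F^j(I')$, $0\le j<P$, are pairwise disjoint, so $I'$ contains no periodic point of period less than $P$.

\begin{defi}\label{def:tame}
Given $\tau\ge0$, the map $F$ is \emph{tame} if
$$N(u)\ge-\tau\quad\text{and}\quad(2.7-u)\,N(u)\le\tfrac12\qquad\text{for all }u\in[-\beta,\beta].$$
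\end{defi}

\begin{prop}\label{prop:tame}
For a small absolute $\tau>0$ and a large absolute $k_0$, the map $F$ is tame at every level.
\end{prop}

At level $0$ we have $N=0$. The inductive step occupies \S\S\ref{sec:doub}--\ref{sec:tip}.

The tolerance $\tau$ is needed only after a tip type, where $N$ is small but of unknown sign. If all the types are extremal, one can take $\tau=0$. We write all computations for $\tau=0$. For $\tau>0$, the inequalities which use $N\ge0$ acquire errors $O(\tau)$. These are uniform in $P$, since all sums that occur converge geometrically. Each numerical bound that we deduce has room to spare, so it persists for small $\tau$. We fix such a $\tau$, and choose $k_0$ afterwards.

\subsection{Bounds for tame maps}
Let $F$ be tame. For $u<2.7$, put
$$E(u)=(1-u/2.7)^{-1/2},\qquad Q(u)=\int_0^uE=5.4\big(1-\sqrt{1-u/2.7}\big).$$
Then $h$ is convex and $h'/E$ is non-increasing. Therefore
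\begin{equation}\label{eqn:sandwich}
1+su\le h(u)\le1+sQ(u),\qquad\frac1t\le s\le\frac1{|Q(-t)|}.
\end{equation}
The mean of the increasing convex function $h'$ on $[-t,0]$ is $1/t$. Hence
\begin{equation}\label{eqn:left}
h(u)\le1+u/t\ \text{ on }[-t,0],\qquad h'(u)\le1/t\ \text{ for }u\le-t/2 .
\end{equation}
For $v>-t$, let $d=t+v$ and $\nu=N(v)$. Since $0\le N\le\nu$ on $[-t,v]$,
\begin{equation}\label{eqn:logder}
\frac1{2d}\le\frac{g'(v)}{g(v)}=\frac{h'(v)}{2h(v)}\le\frac{\nu}{2(1-\exp(-\nu d))}\le\frac1{2d}+\nu\min\Big\{\frac12,\ \frac14+\frac{\nu d}{24}\Big\}.
\end{equation}
Finally, let $u\ge0$ and write $h'(u)=s_1E(u)$. Then $s_1\le s$ and $h(u)\ge1+s_1Q(u)$. So, for any $\sigma\ge s$,
\begin{equation}\label{eqn:Lambda}
\frac1{g'(u)}\ge\Lambda_\sigma(u):=\frac{2\sqrt{1+\sigma Q(u)}}{\sigma E(u)} .
\end{equation}
With $w=1/E(u)$, the square of $\Lambda_\sigma$ is proportional to $w^2(1+5.4\sigma(1-w))$. Thus on any interval, $\Lambda_\sigma$ attains its minimum at an endpoint.

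\begin{lem}\label{lem:basic}
A tame map satisfies
$$t\ge1.12,\qquad s\le0.96,\qquad1.4<\beta<1.8,\qquad0.629\le a\le0.77,$$
$$g'\le1/2.08\ \text{ on }[0,\beta],\qquad|g(V_0)|\le0.654 .$$
\end{lem}
\begin{proof}
We have $t^2=h(e)\ge1+se$ and $h(-1)\ge(t-1)\,sE(-t)$. So \eqref{eqn:high} gives
$$(t+1)^2(t-1)>s^3E(-t).$$
If $t\le1.12$, the left side is less than $0.54$, while $s\ge1/t$ makes the right side greater than $0.59$. If $s\ge0.96$, then $t<1.143$ by \eqref{eqn:sandwich}; the left side is less than $0.66$ and the right side exceeds $0.74$.

Next, $1+0.96\,Q(1.8)<3.2<1.8^2$ gives $\beta<1.8$, and $\beta^2\ge1+\beta/t\ge2$. The bounds on $a$ follow from $1-0.96a\le a^2\le1-a/t$, as $a^2=h(-a)$. For the derivative, use $\Lambda_{0.96}(0)>2.083$ and $\Lambda_{0.96}(1.8)>2.14$. Finally, $|g(V_0)|=g(a)-a\le\sqrt{1+0.96\,Q(a)}-a$. This decreases in $a$, and is less than $0.6532$ at $0.629$.
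\end{proof}

For the extremal type of period $P$, the next map is a rescaling of $-F^P|_{I'}$. Before rescaling, its inverse branch is
$$h_*(u)=h\big(-g^{P-1}(-u)\big),\qquad u\in I'.$$
Put $v=-u$, $x_j=g^j(v)$ and $w_j=(g^j)'(v)$. Since $g''/g'=N-g'/g$, the nonlinearity $N_*=h_*''/h_*'$ is
\begin{equation}\label{eqn:Nstar}
N_*(u)=\sum_{j=0}^{P-2}w_j\Big(\frac{g'(x_j)}{g(x_j)}-N(x_j)\Big)+w_{P-1}\,N(-x_{P-1}).
\end{equation}
The nonlinearity at the next level is $u\mapsto\zeta N_*(\zeta u)$, where $\zeta=\sqrt{h_*(0)}$.

\subsection{Doubling}\label{sec:doub}
\begin{lem}\label{lem:doub}
If $F$ is tame and $P=2$, then $t\le1.3$, $e\le a\le0.687$, and the next map is tame.
\end{lem}
\begin{proof}
As $F^2(0)\in I'$, we have $e\le a$ and $t^2\le1+Q(a)/|Q(-t)|$. Suppose $t\ge1.3$, so $|Q(-t)|>1.172$. From $Q(0.77)<0.835$ we get $t<1.31$. Then $a^2\le1-a/t$ gives $a<0.69$ and $Q(a)<0.741$. So $t^2<1.64$, a contradiction. Hence $t\le1.3$, and consequently $a\le0.687$.

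Let $|v|\le a$. By \eqref{eqn:Nstar} and \eqref{eqn:logder},
$$N_*(u)\ge\frac1{2(t+v)}-\frac1{2(2.7-v)}>0,$$
because $t+2a\le2.674$.

For the upper bound, we first check that $g'\le0.72$ on $[-a,a]$. By convexity of $g'$ and Lemma~\ref{lem:basic}, only the point $-a$ matters. If $t\le1.25$, then $a>t/2$ and $h'(-a)\le1/t<0.9$. If $t\ge1.25$, then $h'(-a)\le s<0.9$ by \eqref{eqn:sandwich}. In both cases $g'(-a)=h'(-a)/(2a)<0.72$.

In \eqref{eqn:logder} we now have $\nu d<1/2$. Also $N(-g(v))\le\nu$, since $-g(v)\le-a\le v$. Thus
$$N_*(u)\le\frac1{2(t-u)}+(0.271-1+0.72)\,\nu\le\frac1{2(t-u)} .$$
The nonlinearity at the next level is therefore at most $1/(2(t/\zeta-u))$. Here $\zeta^2=h(-1)\le1-1/t$. The function $t^3/(t-1)$ decreases on $(1,1.3]$, so $(t/\zeta)^2>7.32>2.7^2$.
\end{proof}

\subsection{Extremal types of period at least three}
\begin{lem}\label{lem:ext}
If $F$ is tame and its type is extremal with $P\ge3$, then the next map is tame.
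\end{lem}
\begin{proof}
Since $F^P$ has a maximum at $0$, we have $F^P(0)>0$, and so $e=g^{P-2}(F^P(0))>1$. Hence $t^2>1+s$. With \eqref{eqn:sandwich} and $|Q(-1.35)|>1.21$, this gives
$$t\ge1.32,\qquad s\le0.83,\qquad a\ge0.667 .$$
Moreover $t\le1.55$. Otherwise $s<0.73$ and $1+sQ(1.55)<1.55^2$, which would give $\beta<t$. Likewise $1+0.83\,Q(1.65)<1.65^2$, so $\beta<1.65$. Evaluating $\Lambda_{0.83}$ at the endpoints, we obtain
$$g'\le1/2.4\ \text{ on }[0,\beta],\qquad g'\le1/2.63\ \text{ on }[0.81,1.17].$$
On $[-a,0]$ we have $g'\le s/(2a)<0.623$.

\emph{The size of $I'$.} We know that $b<a$, $h_*(b)=b^2$ and $h_*(-b)\le0$. By \eqref{eqn:left},
$$b^2\le|g^{P-1}(I')|/t\le|g^2(I')|/1.32 .$$
This first gives $b\le2\cdot0.623/(2.4\cdot1.32)<0.4$. It follows that $g(I')\subset[0.81,1.17]$ and, by \eqref{eqn:sandwich},
$$|g(I')|=\frac{h(b)-h(-b)}{g(b)+g(-b)}\le\frac{s\,(Q(b)+b)}{\sqrt{1+sb}+\sqrt{1-sb}}\le0.86\,b .$$
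Therefore $b\le0.86/(2.63\cdot1.32)<1/4$.

\emph{Lower bound.} As $N_*$ is non-decreasing, it suffices to take $v=b$. Using $w_jg'(x_j)/g(x_j)=w_{j+1}/x_{j+1}$ and $N\ge0$, we rearrange \eqref{eqn:Nstar} to get
$$N_*(-b)\ge-N(b)+\sum_{j=1}^{P-1}\frac{w_j}{x_j}\big(1-x_jN(x_j)\big).$$
Each term of the sum is non-negative, because $x_j<1.8$. We keep the first two. We have $1\le x_1\le1.105$ and $x_2\le\sqrt{1+0.83\,Q(1.105)}<1.428$. Hence $x_1N(x_1)<0.3464$ and $x_2N(x_2)<0.5614$. By \eqref{eqn:logder},
$$\frac{w_1}{x_1}\ge\frac1{2(t+b)}\ge\frac1{3.6},\qquad
\frac{w_2}{x_2}\ge\frac{w_1}{x_1}\cdot\frac{x_1}{2(t+x_1)}\ge\frac1{3.6\cdot5.1}.$$
So the sum exceeds $(0.6536+0.4386/5.1)/3.6>0.2054$, whereas $N(b)\le1/4.9<0.2041$. Thus $N_*>0$.

\emph{Upper bound.} For $|v|\le1/4$, we have $x_j\ge0.89$ for $j\ge1$, and $w_1\le0.467$. Hence $\sum_{j\ge1}w_j\le0.81$. By \eqref{eqn:logder}, the $j$th bracket in \eqref{eqn:Nstar} is at most $1/(2(t+x_j))$. This is less than $0.468$ for $j=0$, and less than $0.227$ for $j\ge1$. Also $N(-x_{P-1})<0.227$. So $N_*<0.66$.

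Let $\beta_*=b/\zeta$ be the value of $\beta$ at the next level. As $h_*$ is convex, $\beta_*^2\ge2$, just as in Lemma~\ref{lem:basic}. For $|u|\le\beta_*$,
\[(2.7-u)\,\zeta N_*(\zeta u)\le(2.7+\beta_*)\,\frac{0.165}{\beta_*}<\frac12 .\qedhere\]
\end{proof}

\subsection{Tip types}\label{sec:tip}
\begin{lem}\label{lem:tip}
Let $F$ be tame, with a tip type of large depth $k$. There is a nice interval $V=(-r,r)\supset I'$, with $F(r)=-g^{k-1}(r)$ and $r\lesssim2^{-k/2}$, such that:
\begin{itemize}
\item[(i)] $F^j(0)\notin V$ for $0<j<P$;
\item[(ii)] if $x\in[t,\beta)$ enters $V$, and $L'$ is the first entry component containing $x$, then $|h(-L')|\lesssim r^3$.
\end{itemize}
If $k\ge k_0$, the next map is tame.
\end{lem}
\begin{proof}
On $[0,\beta]$, $g$ is a uniform contraction with bounded nonlinearity. So $(g^{k-1})'\sim\sigma$ there, where $\sigma=(g^{k-1})'(0)\le2^{1-k}$. Also $h'\sim1$. The points $F^2(0),\dots,F^{k+1}(0)$ are positive, so $t=g^{k-1}(F^k(0))$ and $F^k(0)>1$.

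As $z$ increases from $0$ until $F(z)=-g^{k-1}(0)$, the value $F^k(z)$ decreases from $F^k(0)$ to $0$. Let $r$ be the fixed point of $F^k$ on this interval. Then
$$r^2=h(-g^{k-1}(r))-h(-t)\sim\sigma\,(F^k(0)-r).$$
So $r$ is small and $r^2\sim\sigma$. The other points of its cycle have modulus at least $1$, so $V$ is nice. As $k<P$, we have $I'\subset V$.

The first $k$ images of a point of $V$ consist of one negative point followed by $k-1$ positive ones. If $F^j(0)\in V$ with $0<j<P$, the type would contain a second run of at least $k-2$ pluses. This proves (i).

In (ii), $L'=g^{k-1}(L'')$, where $L''\subset(r,\beta)$ is the first entry component containing $F^{k-1}(x)>1$. By \eqref{eqn:entry}, $|h(-L')|\lesssim\sigma r\sim r^3$.

Taking $x=t$ gives $b^2\lesssim r^3$. By (i), the inverse branch $h_*$ of the next level extends to a diffeomorphism on $V$, with non-negative Schwarzian derivative. So $|h_*'|^{-1/2}$ is positive and concave on $V$, and $|h_*''/h_*'|\le2/(r-b)$ on $I'$. Thus $\beta|N|\le2b/(r-b)\lesssim\sqrt r$ at the next level. For large $k$, this implies tameness.
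\end{proof}

Proposition~\ref{prop:tame} follows from Lemmas~\ref{lem:doub}, \ref{lem:ext} and~\ref{lem:tip}.

\begin{lem}\label{lem:count}
For large $P$, a proportion at least $2^{-8}$ of the types of period $P$ are tip types of depth at least $k_0$.
\end{lem}
\begin{proof}
Let $k=\lceil\log_2P\rceil+3$. Consider words made of a minus, $k$ pluses, a minus and $P-k-3$ further signs. At least half of them have no second run of $k-2$ pluses, since $P2^{2-k}\le1/2$. This gives at least $2^{P-8}/P$ words. Each precedes all its shifts in the itinerary order, so it is realized by a real superattracting parameter \cite{CE}. None has an intermediate renormalization, which would produce a second run of at least $k-1$ pluses. The number of real superattracting parameters of period $P$ is asymptotic to $2^{P-1}/P$ \cite{MSS}.
\end{proof}

\section{Derivatives at precritical points}\label{sec:der}

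We now prove \eqref{eqn:24}. At a level with $P\ge3$, let $V=V_0$ if the type is extremal, and let $V$ be as in Lemma~\ref{lem:tip} otherwise. In both cases $I'\subset V$, and $0$ first returns to $V$ at time $P$. We also put
$$L_j:=h(-g^j(V_0)),\qquad j\ge1 .$$
As a function of $z^2$, the iterate $F^{j+1}$ maps $L_j$ diffeomorphically onto $V_0$. The interval $L_j$ contains $0$ only if $t\in g^j(V_0)$.

\begin{lem}\label{lem:side}
If $P\ge3$, every precritical point $\eta\in V\setminus I'$ lies in an interval contained in $V\setminus I'$ which some iterate of $F$ maps diffeomorphically onto $V$.
\end{lem}
\begin{proof}
Let $V^1\supset I'$ be the central component of the first return map to $V$. The map $F^P$ sends each component of $V^1\setminus I'$ diffeomorphically onto a component of $V\setminus I'$. The $F^P$-orbit of $\eta$ cannot stay in $V^1\setminus I'$, as $\eta$ is precritical. When it leaves, it lies in a non-central component of the first return map. Pull this component back to $\eta$.
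\end{proof}

\subsection{The real axis}
\begin{prop}\label{prop:real}
Every real precritical point $\eta\ne0$ has $D(\eta)\ge2$. If $\eta\in I_n$, then $K_{I_n}(\eta)\ge5/4$.
\end{prop}
\begin{proof}
By \eqref{eqn:terminal}, we may assume that $\eta$ is terminal. Work at the level where $b<|\eta|<\beta$, and take $\eta>0$. On $(a,\beta)$ we have $|F(x)|<x$. So if $\eta>a$, then $\eta=1$ and $D(\eta)=2/s>2$.

If $\eta<a$, then $P\ge3$. If $\eta\in V=(-r,r)$, Lemma~\ref{lem:side} places $\eta^2$ in an interval $L\subset(0,r^2)$ which is mapped onto $V$, and Lemma~\ref{lem:length} applies. There remains a tip type with $r<\eta<a$. Then $a<-F(\eta)<g^{k-1}(r)$, so $\eta^2\in L_j$ for some $j\le k-1$. Since $g^{k-1}(a)<t$, we have $L_j\subset(0,a^2)$. Apply Lemma~\ref{lem:length} with $V_0$.

For the second claim, work at level $n$. If $|\eta|<a$, then $K_{I_n}(\eta)\ge2(1-a^2/\beta^2)>5/4$ by Lemma~\ref{lem:basic}. Otherwise $|\eta|=1$. By \eqref{eqn:sandwich}, $\beta$ is at least the positive root $\beta_0$ of $\beta_0^2=1+s\beta_0$, and $\beta_0<1.59$. Hence
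\[K_{I_n}(\eta)\ge\frac2s\,(1-\beta_0^{-2})=\frac2{\beta_0}>\frac54 .\qedhere\]
\end{proof}

\subsection{The imaginary axis}
\begin{prop}\label{prop:imag}
Every precritical point $iy$, with $y\ne0$ real, has $D(iy)\ge4$.
\end{prop}
\begin{proof}
At level $0$, the number $-y^2$ lies in the range of $h$. In the original coordinate, these ranges shrink to $0$ by \eqref{eqn:entry}. Work at the last level where $-y^2$ is in the range. Then
$$x:=-F(iy)\in(t,\beta),\qquad-y^2=h(-x).$$

We shall use the following remark when $P\ge3$. Suppose that $-y^2$ lies in the interval $L\ni0$ which $F^P$, as a function of $z^2$, maps onto $V$. By the choice of level, $F^P(iy)\notin I'$. Since $F^P(0)\in I'$, Lemma~\ref{lem:side} gives a subinterval of $L\cap(-\infty,0)$ which contains $-y^2$ and is mapped diffeomorphically onto $V$. Lemma~\ref{lem:length} can be applied to this subinterval.

\emph{Tip types.} By Lemma~\ref{lem:tip} and the remark, Lemma~\ref{lem:length} applies with $|L|\lesssim r^3$. So $D(iy)>4$ if $k_0$ is large.

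\emph{Extremal types.} We have $-y^2\in L_j$ for some $j\ge P-1$, and $0\notin L_j$ for $j\ge P$. If $P=2$, the choice of level excludes $j=1$. By \eqref{eqn:left} and Lemma~\ref{lem:basic}, for $j\ge3$,
$$|L_j|\le\frac{0.654}{2.08^2\cdot1.12}<0.35\,a^2 .$$
So $D(iy)>4$ by Lemma~\ref{lem:length}, using the remark if $j=P-1$. If $j=2$ and $P=3$, then $t>g^2(0)$, so
$$|L_2\cap(-\infty,0)|\le\frac{|g^2((0,a))|}{t}\le\frac a{2.08^2\cdot1.12}<0.35\,a^2,$$
and the remark applies again. Only the case $j=P=2$ remains. Let $\eta=F^3(iy)\in V_0$.

\emph{Doubling, $\eta\ne0$.} By Lemma~\ref{lem:doub} and \eqref{eqn:sandwich}, $g(V_0)\subset[0.62,1.32]$. On this interval $\Lambda_{0.96}>2.33$. So $|L_2|\le0.654/(2.33\cdot1.12)<0.251$. Now $V_0$ is the interior of $I_{n+1}$, so $K_{V_0}(\eta)\ge5/4$ by Proposition~\ref{prop:real}. Lemma~\ref{lem:length} gives
$$D(iy)\ge\frac{3\sqrt3}2\cdot\frac{0.629}{\sqrt{0.251}}\cdot\frac54>4.07 .$$

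\emph{Doubling, $\eta=0$.} The orbit is $iy\mapsto-x\mapsto1\mapsto0$, and
$$D(iy)^2=\frac{4y^2}{h'(-x)^2}\cdot\frac{4x^2}{h'(1)^2}\cdot\frac4{s^2}.$$
By convexity, $y^2\ge(x-t)h'(-x)$, and $h'(-x)\le1/t$. Next, as $h'/E$ is non-increasing,
$$x-t\ge\frac{x^2-t^2}{2x}=\frac{h(1)-h(e)}{2x}\ge\frac{h'(1)}{E(1)}\cdot\frac{Q(1)-Q(e)}{2x}.$$
Using $h'(1)\le sE(1)$, $E(1)^2=27/17$ and $x^2=h(1)\ge1+s$, we obtain
$$D(iy)^2\ge32\cdot\frac{17}{27}\cdot\frac{t\sqrt{1+s}}{s^3}\,\big(Q(1)-Q(e)\big).$$
If $e\le0.6$, then $Q(1)-Q(e)>0.477$. With $t\ge1.12$ and $s\le0.96$, the right side exceeds $17$.

If $e\ge0.6$, then $t\ge\sqrt{1+0.6s}$. This forces $s\le0.9$, by \eqref{eqn:sandwich} and $|Q(-1.24)|>1.12$. Hence $t\sqrt{1+s}/s^3>2.34$. As $e\le0.687$, we have $Q(1)-Q(e)>0.377$, and the right side again exceeds $17$.
\end{proof}

\section{Dimension of the Julia set}\label{sec:dim}

By Propositions~\ref{prop:real} and~\ref{prop:imag}, Theorem~\ref{theo:crit} applies to $f$. The preimages of $\R$ form a countable union of analytic arcs, which has dimension $1$. It remains to rule out orbits which approach the real line tangentially.

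\begin{lem}\label{lem:tangent}
There is no orbit $z_j=f^j(z_0)$ in $\J_c\setminus\R$ with $|\Im z_j|/|z_j|\to0$.
\end{lem}
\begin{proof}
Suppose there is one. Discarding finitely many terms, we may assume that $|\Im z_j|<|\Re z_j|$, that is, $\Re z_{j+1}>c$, for all $j\ge0$. We first show that the orbit stays away from $0$.

For an interval $L$, let $\Delta(L)$ be the open disc with diameter $L$. Write $I_n=[-r_n,r_n]$, and let $L^*$ be the first entry component of $(-r_n,r_n)$ containing $c$. By \eqref{eqn:sandwich}, $h(-\beta)>-\beta^2$. In the original coordinate this says that $L^*\subset(c-r_n^2,c+r_n^2)$, so
\begin{equation}\label{eqn:trap}
f^{-1}(\Delta(L^*))\subset\Delta(I_n).
\end{equation}

Suppose that $m$ is the first time at which $z_m\in\Delta(I_n)$. We claim that each $z_j$, $j\le m$, lies in $\Delta(L)$ for some interval $L$ which $f^{m-j}$ maps diffeomorphically onto $(-r_n,r_n)$. Assume this for $z_{j+1}$, with interval $L$. If $c\in L$, then $L\subset L^*$ by niceness, and \eqref{eqn:trap} contradicts the choice of $m$. Nor can $L$ lie to the left of $c$, as $\Re z_{j+1}>c$. So $L$ lies to the right of $c$ and has two real preimages. By the Schwarz lemma for slit planes \cite[Chapter VI]{MS}, $z_j$ lies in the disc over one of them. This proves the claim.

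For $j=0$, the claim and \eqref{eqn:entry} give $|\Im z_0|\le r_n$. Hence, for large $n$, the orbit never enters $\Delta(I_n)$.

The $\omega$-limit set of $z_0$ is thus a compact invariant subset of $\R\setminus\{0\}$, so $|Df^M|>3$ on it for some $M$. For large $j$,
$$|\Im z_{j+M}|=|\Im z_j|\prod_{i=0}^{M-1}|2\Re z_{j+i}|\ge2\,|\Im z_j| .$$
This is impossible, since $0\ne\Im z_j\to0$.
\end{proof}

Therefore $\J_c$ has zero $\delta$-dimensional Hausdorff measure for $\delta=2-10^{-5}$, and Theorem~\ref{theo:main} is proved.

\end{document}
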